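\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand{\co}{{\rm co}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{Hopf images and the Bergman--Isaacs bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16W22, 16T05, 16N40}

\begin{abstract}
We prove that if a group $G$ of order $n$ acts on a ring $R$ without $n$-torsion, and if $(R^G)^d=0$, then $R^{nd}=0$. This bound is optimal, and answers a question going back to Bergman and Isaacs. The same bound holds for actions of semisimple Hopf algebras of dimension $n$, and for finitely supported coactions of inner linear cosemisimple Hopf algebras. The proof rests on the invariance of Harder--Narasimhan filtrations under coactions.
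\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to find the optimal bound in the Bergman--Isaacs theorem. Let $G$ be a group of order $n$, acting by automorphisms on an associative ring $R$ which need not have a unit and has no $n$-torsion. Bergman and Isaacs proved in 1973 that if the fixed ring $R^G$ is nilpotent, then so is $R$ \cite{bi}. This is one of the basic tools of noncommutative Galois theory \cite{kh,mo1,pa}.

For solvable $G$ they showed that $R^G=0$ implies $R^n=0$, whereas for arbitrary $G$ their bound is more than exponential in $n$. The question whether $R^n=0$ holds for every group goes back to their paper. To our knowledge it has remained open, and no bound polynomial in $n$ was known. We prove that for every finite group
$$(R^G)^d=0\quad\Longrightarrow\quad R^{nd}=0.$$
For no value of $n$ and $d$ can the exponent be lowered.

The qualitative theorem was extended to semisimple Hopf algebras by Bahturin and Linchenko \cite{bl}. We obtain the bound $nd$ in that setting too, over any field, with $n$ the dimension of the Hopf algebra. The cases previously known with this bound include solvable groups and gradings by groups \cite{bi,cr}. For commutative algebras acted on by finite groups, the bound is closely related to the theorem of Fleischmann and Fogarty on Noether's bound \cite{fl,fo}.

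The starting point is the case of a grading. Suppose that $R$ is graded by a group of order $n$, with zero identity component, and let $x_m\cdots x_1$ be a non-zero product of homogeneous elements. The partial products
$$1,\quad x_1,\quad x_2x_1,\quad \ldots,\quad x_m\cdots x_1$$
have distinct degrees, so $m<n$. Thus each new factor increases by one a certain count, which cannot exceed $n-1$. For a non-abelian group action there are no homogeneous elements, and we replace the count by a \textsl{slope}. Slopes define a canonical filtration, in the manner of Harder and Narasimhan \cite{hn}. This filtration has two properties:
\begin{enumerate}
\item it is functorial for suitable linear maps, which need not be equivariant;
\item its terms are nevertheless equivariant subspaces.
\end{enumerate}
The first property allows us to multiply by a single element of $R$. The second allows us to compute the gain in slope, which is exactly $1$.

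For the second property we test invariance under a Hopf algebra in a matrix model. In the language of Banica and Bichon \cite{bb}, whatever is invariant in a representation $\pi$ is invariant under the Hopf image of $\pi$, and hence under the whole Hopf algebra if $\pi$ is inner faithful. A matrix model turns the coaction into an invertible operator on a finite-dimensional space, to which the uniqueness of the filtration can be applied. For this reason the method also covers many infinite-dimensional Hopf algebras.

The paper is organized as follows. Section 2 recalls the slope filtration. In Section 3 we prove its invariance under Hopf images. Section 4 contains the nilpotency theorem for comodule algebras. In Section 5 we deduce the results on finite groups and semisimple Hopf algebras, together with a zero-sum theorem for tensor products and a Noether bound. Section 6 deals with optimality and with infinite groups and quantum groups.

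\medskip

\noindent
\textbf{Notations and conventions.} Except in Subsection 5.1 we work over an arbitrary field $k$. Our reference for Hopf algebras is \cite{mo2}. Comodules are right comodules, with coaction $\rho(v)=v_0\otimes v_1$ and coinvariants $V^\co=\{v\mid\rho(v)=v\otimes1\}$. Tensor products carry the coaction $v\otimes w\mapsto v_0\otimes w_0\otimes v_1w_1$. A ring or algebra denoted by $R$ is associative, with no unit required, and $R^m$ is the span of the products of $m$ elements.

\section{Slope filtrations}

In this section we set up the linear algebra that we need. It is a standard form of the Harder--Narasimhan formalism \cite{hn}, as used for filtered spaces in \cite{fw} and for quiver representations in \cite{ki}. We include the short proofs. A finite-dimensional vector space $W$ is fixed throughout the section.

\begin{definition}
A \textbf{pair} $(V,U)$ consists of a finite-dimensional vector space $V$ and a subspace $U\subset V\otimes W$. A \textbf{morphism} $(V,U)\to(V',U')$ is a linear map $f:V\to V'$ such that $(f\otimes{\rm id})(U)\subset U'$. The \textbf{degree} of a subspace $N\subset V$ is
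$$\deg_U(N)=\dim\big(U\cap(N\otimes W)\big).$$
\end{definition}

\begin{lemma}\label{hn}
Let $(V,U)$ be a pair and let $s\in\mathbb R$. Among the subspaces $N\subset V$ maximizing
$$\varphi(N)=\deg_U(N)-s\dim N$$
there is one, denoted $V_s(U)$, which contains all the others. Any morphism $f:(V,U)\to(V',U')$ maps $V_s(U)$ into $V'_s(U')$.
\end{lemma}

\begin{proof}
The function $\varphi$ takes finitely many values, so it has a maximum. For subspaces $N_1,N_2$, the spaces $U\cap(N_i\otimes W)$ have intersection $U\cap((N_1\cap N_2)\otimes W)$, and their sum lies in $U\cap((N_1+N_2)\otimes W)$. Therefore
$$\varphi(N_1+N_2)+\varphi(N_1\cap N_2)\geq\varphi(N_1)+\varphi(N_2).$$
So a sum of maximizers is a maximizer, which gives the first assertion.

Now put $N=V_s(U)$ and $N'=V'_s(U')$, and let
$$N_0=N\cap f^{-1}(N'),\qquad N''=N'+f(N).$$
Then $f$ induces an isomorphism $N/N_0\simeq N''/N'$. The map induced by $f\otimes{\rm id}$,
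$$U\cap(N\otimes W)\longrightarrow\frac{U'\cap(N''\otimes W)}{U'\cap(N'\otimes W)},$$
has kernel $U\cap(N_0\otimes W)$. Writing $\varphi'$ for the function attached to $(V',U')$, we get
$$\varphi'(N'')-\varphi'(N')\geq\varphi(N)-\varphi(N_0)\geq0.$$
Hence $N''$ is a maximizer, so $N''=N'$ and $f(N)\subset N'$.
\end{proof}

Since the degree is an increasing function of $N$, we have $V_0(U)=V$.

Let $X$ be a finite-dimensional vector space. Exchanging the last two tensor factors, we view $U\otimes X$ as a subspace of $(V\otimes X)\otimes W$, and so obtain a pair $(V\otimes X,U\otimes X)$.

\begin{lemma}\label{amp}
We have $(V\otimes X)_s(U\otimes X)=V_s(U)\otimes X$.
\end{lemma}

\begin{proof}
The maps $v\mapsto v\otimes x$, for $x\in X$, and ${\rm id}\otimes\xi$, for $\xi\in X^*$, are morphisms of pairs. By Lemma \ref{hn}, the former give the inclusion $\supset$ and the latter give the inclusion $\subset$.
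\end{proof}

\section{Slope filtrations and Hopf images}

In this section we show that the slope filtration attached to a subcomodule consists of subcomodules.

\subsection{Invariant subspaces in a matrix model}
Let $H$ be a Hopf algebra and let $\pi:H\to{\rm End}(X)$ be a representation on a finite-dimensional space. Following \cite{bb}, we denote by $I_\pi$ the largest Hopf ideal contained in ${\rm Ker}(\pi)$, and we call $H_\pi=H/I_\pi$ the \textbf{Hopf image} of $\pi$. The representation is \textbf{inner faithful} if $I_\pi=0$, and $H$ is \textbf{inner linear} if it has such a representation.

We will use a slightly weaker condition.

\begin{definition}
The Hopf algebra $H$ is \textbf{residually finite-dimensional} if $\bigcap_\pi I_\pi=0$, where $\pi$ runs over its finite-dimensional representations.
\end{definition}

This agrees with the usual meaning of the term, because each $I_\pi$ is an intersection of kernels of finite-dimensional representations \cite[Proposition 2.2]{bb}. Inner linear Hopf algebras, and in particular finite-dimensional ones, have this property.

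For a comodule $V$, define an operator on $V\otimes X$ by
$$T_V(v\otimes x)=v_0\otimes\pi(v_1)x.$$
It is invertible, with inverse $v\otimes x\mapsto v_0\otimes\pi(S(v_1))x$. The next result is the analogue for subspaces of \cite[Theorem 8.2]{bb}, which concerns morphisms, and its proof follows the same pattern.

\begin{proposition}\label{tan}
Let $V$ be a finite-dimensional comodule and let $N\subset V$ be a subspace such that $T_V(N\otimes X)\subset N\otimes X$. Then $N$ is an $H_\pi$-subcomodule, that is,
$$\rho(N)\subset N\otimes H+V\otimes I_\pi.$$
\end{proposition}

\begin{proof}
Choose a basis $e_1,\ldots,e_m$ of $V$ whose first $r$ vectors span $N$, and write $\rho(e_j)=\sum_ie_i\otimes u_{ij}$. Let $D$ be the span of the $u_{ij}$ with $j\leq r<i$. The formulas $\Delta(u_{ij})=\sum_lu_{il}\otimes u_{lj}$ and $\varepsilon(u_{ij})=\delta_{ij}$ show that $D$ is a coideal. The assumption says that $\pi(D)=0$.

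Define matrices $u^{(p)}$ over $H$ by $u^{(0)}=(u_{ij})$ and $u^{(p+1)}_{ij}=S(u^{(p)}_{ji})$. They are the coefficient matrices of the iterated duals of $V$, and the transpose of $u^{(p+1)}$ is the inverse of $u^{(p)}$. Since $X$ is finite-dimensional, the inverse of an invertible block triangular matrix over ${\rm End}(X)$ is block triangular of the same shape. By induction, $\pi(u^{(p)})$ is block upper triangular for even $p$ and block lower triangular for odd $p$. In other words $\pi(S^p(D))=0$ for all $p\geq0$.

Thus $\sum_pS^p(D)$ is an $S$-stable coideal contained in ${\rm Ker}(\pi)$. It generates a Hopf ideal contained in ${\rm Ker}(\pi)$, so $D\subset I_\pi$.
\end{proof}

\subsection{Invariance of the filtration}

\begin{theorem}\label{inv}
Let $V,W$ be finite-dimensional $H$-comodules, let $U\subset V\otimes W$ be a subcomodule, and let $s\in\mathbb R$. Then $V_s(U)$ is an $H_\pi$-subcomodule of $V$ for every finite-dimensional representation $\pi$. If $H$ is residually finite-dimensional, then $V_s(U)$ is an $H$-subcomodule.
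\end{theorem}

\begin{proof}
Put $N=V_s(U)$ and $Y=T_V(N\otimes X)$. On $V\otimes W\otimes X$ we have, in leg notation,
$$T_{V\otimes W}=T_V^{13}\,T_W^{23}.$$
The operator $T_{V\otimes W}$ maps $U\otimes X$ onto itself, because $U$ is a subcomodule. The operator $T_W^{23}$ maps $N\otimes W\otimes X$ onto itself, because it does not act on the first factor. Hence the image of $Y\otimes W$ in $V\otimes W\otimes X$ is
$$T_V^{13}(N\otimes W\otimes X)=T_{V\otimes W}(N\otimes W\otimes X),$$
and we obtain
\begin{align*}
\deg_{U\otimes X}(Y)&=\dim\big(T_{V\otimes W}(U\otimes X)\cap T_{V\otimes W}(N\otimes W\otimes X)\big)\\
&=\deg_{U\otimes X}(N\otimes X).
\end{align*}
So $Y$ has the same degree and the same dimension as $N\otimes X$. By Lemma \ref{amp}, $N\otimes X$ is the largest maximizer of $\deg_{U\otimes X}-s\dim$. Therefore $Y\subset N\otimes X$, and Proposition \ref{tan} gives the first assertion.

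The coideal $D$ in the proof of that proposition does not depend on $\pi$, and it lies in every $I_\pi$. If $H$ is residually finite-dimensional it is zero, and $N$ is a subcomodule.
\end{proof}

The filtration is therefore determined by the degrees of the subcomodules alone. We use this in the following form.

\begin{corollary}\label{shift}
Assume that $H$ is residually finite-dimensional. Let $V,W$ be finite-dimensional comodules, and let $U,U'\subset V\otimes W$ be subcomodules such that
$$\deg_{U'}(N)=\deg_U(N)+\dim N$$
for every subcomodule $N\subset V$. Then $V_{s+1}(U')=V_s(U)$ for all $s$.
\end{corollary}

\begin{proof}
The functions $\deg_U-s\dim$ and $\deg_{U'}-(s+1)\dim$ agree on subcomodules. By Theorem \ref{inv}, both $V_s(U)$ and $V_{s+1}(U')$ are equal to the largest subcomodule at which this common restriction is maximal.
\end{proof}

\begin{remark}
Let $H=k^G$ be the algebra of functions on a finite group, and let $\pi$ be evaluation at $g\in G$. The proof of Theorem \ref{inv} then reduces to the observation that $g$ is an automorphism of the pair $(V,U)$ up to a change of basis of $W$, so that it preserves $V_s(U)$. Matrix models of higher dimension are needed only when $H$ is not commutative.
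\end{remark}

\section{The nilpotency theorem}

In this section $H$ is a residually finite-dimensional Hopf algebra and $R$ is an $H$-comodule algebra. We let $A=k1\oplus R$ be its unitization, with $1$ coinvariant. For any comodule $W$, the algebra $A$ acts on $A\otimes W$ by left multiplication on the first factor, and the action map $A\otimes(A\otimes W)\to A\otimes W$ is colinear.

\subsection{A criterion for nilpotency}

\begin{proposition}\label{engine}
Let $W$ be a comodule of finite dimension $w$, and let $F,F'$ be subcomodules of $A\otimes W$. Assume that the following conditions hold.
\begin{enumerate}
\item $RF'\subset F$.
\item For every finite-dimensional subcomodule $N\subset A$,
$$\dim\big(F'\cap(N\otimes W)\big)=\dim\big(F\cap(N\otimes W)\big)+\dim N.$$
\end{enumerate}
Then $R^w=0$.
\end{proposition}

\begin{proof}
Let $r_1,\ldots,r_w\in R$, and choose a finite-dimensional subcomodule $Z\subset R$ containing them. Put $V^{(0)}=k1$ and $V^{(i+1)}=ZV^{(i)}$. These are finite-dimensional subcomodules of $A$. Put also
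$$U_i=F\cap(V^{(i)}\otimes W),\qquad U'_i=F'\cap(V^{(i)}\otimes W),\qquad N_i=V^{(i)}_i(U_i).$$
By (2) and Corollary \ref{shift} we have $N_i=V^{(i)}_{i+1}(U'_i)$. By (1), left multiplication by $r_{i+1}$ is a morphism of pairs
$$(V^{(i)},U'_i)\longrightarrow(V^{(i+1)},U_{i+1}).$$
Lemma \ref{hn}, with $s=i+1$, now gives
$$r_{i+1}N_i\subset N_{i+1}\qquad(0\leq i<w).$$
Since $N_0=k1$, it follows that $r_w\cdots r_1\in N_w$.

It remains to see that $N=N_w$ is zero. It maximizes $\deg_{U_w}-w\dim$, so comparison with the zero subspace gives $\deg_{U_w}(N)\geq w\dim N$. It is also a subcomodule, by Theorem \ref{inv}, so (2) gives
$$\deg_{U_w}(N)=\deg_{U'_w}(N)-\dim N\leq(w-1)\dim N.$$
Hence $N=0$.
\end{proof}

\subsection{The bound}
We say that $R$ has \textbf{support of dimension $n$} if there is a subcoalgebra $C\subset H$ of dimension $n$ such that $1\in C$ and $\rho(R)\subset R\otimes C$. When $H$ is finite-dimensional one can always take $C=H$.

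\begin{lemma}\label{reg}
Let $C$ be as above and let $W=S(C)$. Then $W$ is a subcomodule of $H$ of dimension at most $n$, and
$$\dim(N\otimes W)^\co=\dim N$$
for every finite-dimensional subcomodule $N\subset A$.
\end{lemma}

\begin{proof}
The space $W$ is a subcoalgebra, hence a subcomodule. The map $v\otimes h\mapsto v_0\otimes v_1h$ is an automorphism of the vector space $N\otimes H$, with inverse $v\otimes h\mapsto v_0\otimes S(v_1)h$. It transforms the tensor product coaction into ${\rm id}\otimes\Delta$, whose coinvariants are $N\otimes1$. Therefore
$$(N\otimes H)^\co=\{v_0\otimes S(v_1)\mid v\in N\}.$$
This space has dimension $\dim N$, and it is contained in $N\otimes W$.
\end{proof}

\begin{theorem}\label{main}
Let $H$ be a residually finite-dimensional cosemisimple Hopf algebra, let $R$ be an $H$-comodule algebra with support of dimension $n$, and let $d\geq1$. Then $R^{nd}$ is contained in the ideal generated by $(R^\co)^d$. In particular, if $(R^\co)^d=0$ then $R^{nd}=0$.
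\end{theorem}

\begin{proof}
Let $\lambda:H\to k$ be the integral with $\lambda(1)=1$. On any comodule, $P(v)=v_0\lambda(v_1)$ is a projection onto the coinvariants. It commutes with colinear maps and preserves subcomodules.

The ideal $J$ generated by $(R^\co)^d$ is a subcomodule, and the existence of $P$ shows that $(R/J)^\co$ is the image of $R^\co$. Replacing $R$ by $R/J$, we may assume that $(R^\co)^d=0$.

Let $W$ be as in Lemma \ref{reg}, and define subspaces of $A\otimes W$ by
$$E_0=(A\otimes W)^\co,\qquad E_{j+1}=R^\co E_j.$$
They form a decreasing chain, with $E_d=0$. For $0\leq j<d$ consider the subcomodules
$$F_j=RE_j,\qquad F'_j=E_j+F_j.$$
Clearly $RF'_j\subset F_j$. For $r\in R$ and coinvariant $m\in A\otimes W$ we have $P(rm)=P(r)m$. Hence
$$P(F_j)=E_{j+1},\qquad P(F'_j)=E_j,\qquad (1-P)(F_j)=(1-P)(F'_j).$$
Denote this last space by $K_j$.

Let $N\subset A$ be a finite-dimensional subcomodule. Since $P$ preserves $F_j$, $F'_j$ and $N\otimes W$, we have
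\begin{align*}
F_j\cap(N\otimes W)&=\big(E_{j+1}\cap(N\otimes W)\big)\oplus\big(K_j\cap(N\otimes W)\big),\\
F'_j\cap(N\otimes W)&=\big(E_j\cap(N\otimes W)\big)\oplus\big(K_j\cap(N\otimes W)\big).
\end{align*}
We subtract the dimensions and sum over $j$. The sum telescopes, and Lemma \ref{reg} gives
\begin{align*}
\sum_{j=0}^{d-1}\Big(\dim\big(F'_j\cap(N\otimes W)\big)-\dim\big(F_j\cap(N\otimes W)\big)\Big)
&=\dim(N\otimes W)^\co\\
&=\dim N.
\end{align*}
Thus the subcomodules $F=\bigoplus_jF_j$ and $F'=\bigoplus_jF'_j$ of $A\otimes W^{\oplus d}$ satisfy both conditions of Proposition \ref{engine}. Since $\dim W^{\oplus d}\leq nd$, we conclude that $R^{nd}=0$.
\end{proof}

Without cosemisimplicity, the vanishing of $R^\co$ does not imply nilpotency \cite{bi,bl}. The bound survives under a stronger assumption on $R$.

\begin{proposition}
Let $H$ be any residually finite-dimensional Hopf algebra, and let $R$ be an $H$-comodule algebra with support of dimension $n$. If the trivial comodule is not a subquotient of $R$, then $R^n=0$.
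\end{proposition}

\begin{proof}
Take $W$ as in Lemma \ref{reg}, and put $E=(A\otimes W)^\co$, $F=RE$ and $F'=E+F$. Then $RF'\subset F$. The comodule $F$ is a quotient of a direct sum of copies of $R$, so $E$ and $F$ have no simple subquotient in common. It follows that $F'=E\oplus F$, and that every subcomodule $Z\subset F'$ equals $(Z\cap E)\oplus(Z\cap F)$. Taking $Z=F'\cap(N\otimes W)$ and using Lemma \ref{reg}, we get condition (2) of Proposition \ref{engine}.
\end{proof}

\section{Finite groups and semisimple Hopf algebras}

We now return to the situations discussed in the introduction.

\subsection{Finite groups}
Let $G$ be a group of order $n$. An algebra on which $G$ acts by automorphisms is a $k^G$-comodule algebra, and $k^G$ is cosemisimple when $n\neq0$ in $k$. So Theorem \ref{main} applies to such algebras. The case of arbitrary rings follows by considering the universal example. We write $t(x)=\sum_{g\in G}g(x)$.

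\begin{theorem}\label{groups}
Let $G$ be a group of order $n$ and let $d\geq1$. There is an integer $c\geq0$ such that, for every ring $R$ with an action of $G$, the set $n^cR^{nd}$ is contained in the ideal generated by $t(R)^d$.

In particular, if $R$ has no $n$-torsion and $(R^G)^d=0$, then $R^{nd}=0$.
\end{theorem}

\begin{proof}
Put $m=nd$. Let $Y$ be the free $\Z G$-module on $y_1,\ldots,y_m$, and let $\mathcal F=\bigoplus_{i\geq1}Y^{\otimes i}$, with tensor products over $\Z$. The ideal $J$ generated by $t(\mathcal F)^d$ is graded and $G$-stable. Put $Q=\mathcal F/J$.

Let $p$ be a prime not dividing $n$. The fixed ring of the $\mathbb F_p$-algebra $Q/pQ$ is $t(Q/pQ)$, whose $d$-th power is zero. By Theorem \ref{main} we have $(Q/pQ)^m=0$, so the homogeneous component $Q_m$ satisfies $Q_m=pQ_m$. This holds for all such $p$, and $Q_m$ is a finitely generated abelian group. Hence $Q_m$ is finite and is killed by some power $n^c$. In particular $n^cy_1\cdots y_m\in J$.

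Given $x_1,\ldots,x_m\in R$, there is an equivariant ring morphism $\mathcal F\to R$ sending $y_i$ to $x_i$. It maps $J$ into the ideal generated by $t(R)^d$, which proves the first assertion. The second follows because $t(R)\subset R^G$.
\end{proof}

\subsection{Semisimple Hopf algebras}
Let $L$ be a semisimple Hopf algebra of dimension $n$. An $L$-module algebra is a comodule algebra over the finite-dimensional cosemisimple Hopf algebra $L^*$, and its invariants are the coinvariants. Theorem \ref{main} takes the following form.

\begin{theorem}\label{hopf}
Let $L$ be a semisimple Hopf algebra of dimension $n$, over any field, and let $R$ be an $L$-module algebra. Then $R^{nd}$ is contained in the ideal generated by $(R^L)^d$, for every $d\geq1$.
\end{theorem}

Any sequence of $n$ elements in a group of order $n$ contains a block of consecutive terms with product $1$. Theorem \ref{hopf} yields the same statement for representations.

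\begin{corollary}\label{zero}
For any $L$-modules $V_1,\ldots,V_n$ we have
$$V_1\otimes\cdots\otimes V_n=\sum_{1\leq i\leq j\leq n}V_1\otimes\cdots\otimes(V_i\otimes\cdots\otimes V_j)^L\otimes\cdots\otimes V_n.$$
\end{corollary}

\begin{proof}
Let $R=\bigoplus_{i\leq j}V_i\otimes\cdots\otimes V_j$. Define the product of the summands indexed by $(i,j)$ and $(i',j')$ to be concatenation if $i'=j+1$, and zero otherwise. Then $R^n$ is the left-hand side. The right-hand side is the component of index $(1,n)$ of the ideal generated by $R^L$.
\end{proof}

We also obtain a Noether bound. For finite groups acting on commutative algebras it is the theorem of Noether, Fleischmann and Fogarty \cite{fl,fo}, and the passage from the ideal to the generators is the classical one. Other degree bounds for Hopf actions are given in \cite{kwz}.

\begin{corollary}
Let $B=\bigoplus_{i\geq0}B_i$ be a graded algebra with $B_0=k$, generated by $B_1$, on which $L$ acts preserving the grading. Then the two-sided ideal $BB_+^LB$ contains $B_i$ for all $i\geq n$. If moreover $B_+^LB\subset BB_+^L$, for instance if the invariants are central, then $B^L$ is generated in degrees at most $n$.
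\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{hopf} for $R=B_+$ and $d=1$. Under the additional assumption it gives $B_n=\sum_{j=1}^nB_{n-j}B_j^L$, and hence $B_m=\sum_{j=1}^nB_{m-j}B_j^L$ for $m>n$. Applying the projection $P$ onto the invariants, we get $B_m^L=\sum_{j=1}^nB^L_{m-j}B_j^L$. We conclude by induction on $m$.
\end{proof}

Some assumption is necessary for the second assertion, since there are noncommutative examples whose invariants need generators of degree greater than $|G|$ \cite{fkmp}.

\section{Optimality and further examples}

\subsection{Optimality}
The following standard example shows that the exponent in Theorems \ref{groups} and \ref{hopf} is the best possible function of $n$ and $d$.

\begin{example}
Let $R=x\C[x]/(x^{nd})$, and let a generator of $\Z/n\Z$ multiply $x$ by a primitive $n$-th root of unity. The fixed ring is generated by $x^n$, so its $d$-th power is zero, while $x^{nd-1}\neq0$.
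\end{example}

The bound is in fact attained by each solvable group. We include a proof for completeness.

\begin{proposition}
Let $G$ be a solvable group of order $n>1$. There is a $\C$-algebra $R$ with an action of $G$ such that $R^G=0$ and $R^{n-1}\neq0$.
\end{proposition}

\begin{proof}
Say that a non-zero linear form $\phi$ on a tensor product of $G$-modules $V_1\otimes\cdots\otimes V_m$ is \textsl{zero-sum free of length $m$} if it vanishes on all the subspaces
$$V_1\otimes\cdots\otimes(V_i\otimes\cdots\otimes V_j)^G\otimes\cdots\otimes V_m.$$
Given such a form, take the algebra constructed as in the proof of Corollary \ref{zero}, and divide it by the ideal generated by its invariants. The quotient $R$ satisfies $R^G=0$ and $R^m\neq0$.

We construct a form of length $n-1$ by induction on $n$, starting from the empty tensor product for the trivial group. Let $K$ be a non-trivial abelian normal subgroup of $G$, with characters $\chi_1,\ldots,\chi_a$, and let $\phi'$ be a zero-sum free form of length $n/a-1$ for $G/K$. For $1\leq i<a$, choose a non-zero form $\xi_i$ on the regular representation of $G$ which transforms under $K$ by $\chi_i\chi_{i+1}^{-1}$. Then
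$$\phi=\phi'\otimes\xi_1\otimes\phi'\otimes\cdots\otimes\xi_{a-1}\otimes\phi'$$
has length $n-1$. If an interval of tensor factors lies inside one copy of $\phi'$, the required vanishing holds by induction. Otherwise the interval contains exactly $\xi_i,\ldots,\xi_j$ among the $\xi$'s, for some $i\leq j$. When $K$ acts on the factors of this interval alone, $\phi$ transforms by $\chi_i\chi_{j+1}^{-1}\neq1$, so it again vanishes on the corresponding subspace.
\end{proof}

\subsection{Infinite groups and quantum groups}
For a grading with finite support, the bound $nd$ is due to Cohen and Rowen \cite{cr}. Theorem \ref{main} gives analogues in which the degrees are replaced by irreducible representations.

\begin{example}
Let $G$ be a complex reductive group acting rationally on an algebra $R$. Assume that only the irreducible representations $V_1=\C,V_2,\ldots,V_r$ can occur in $R$. The Hopf algebra $\mathcal O(G)$ is cosemisimple, and its one-dimensional representations separate its elements. Hence
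$$(R^G)^d=0\quad\Longrightarrow\quad R^{nd}=0,\qquad\text{where } n=\sum_{i=1}^r(\dim V_i)^2.$$
\end{example}

\begin{example}
The same implication holds for every compact quantum group whose Hopf algebra of representative functions is residually finite-dimensional, and in particular for every one admitting an inner faithful matrix model. This covers the free quantum groups $O_N^+$ and $U_N^+$ for $N\neq3$ \cite{ch}, and the quantum permutation groups $S_N^+$ \cite{bcf}.
\end{example}

We finish with two points that our method leaves open.

\begin{question}
Is there a non-solvable group $G$ acting on a $\C$-algebra $R$ with $R^G=0$ and $R^{|G|-1}\neq0$?
\end{question}

\begin{question}
Does Theorem \ref{main} hold for every cosemisimple Hopf algebra, without the assumption of residual finite-dimensionality?
\end{question}

\end{document}
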